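# Global Prandtl layer expansions for steady magnetohydrodynamic flows past a moving plate with a sharp leading edge

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct steady solutions of the two-dimensional viscous, resistive MHD equations in the whole plane outside a semi-infinite moving plate. The leading edge is included and no inflow data are imposed. The velocity mismatch is small, the magnetic Prandtl number is arbitrary, and the outer flow is any super-Alfvénic stream $(1,0,\sigma,0)$, $0\le\sigma<1$. The self-similar boundary layer, written in parabolic coordinates, approximates the solution uniformly in the plane and in the viscosity. We derive a two-term drag law of Imai's type and prove that solutions of this kind do not exist for $\sigma>1$.

## 1. Introduction

### 1.1. Formulation of the problem

Let $\Sigma=[0,\infty)\times\{0\}$, $\Omega=\mathbb R^2\setminus\Sigma$ and $r=\sqrt{x^2+y^2}$. For fixed $\nu,\kappa>0$ we consider
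$$
\begin{cases}
u\cdot\nabla u-B\cdot\nabla B+\nabla p=\nu\varepsilon\Delta u,\\
u\cdot\nabla B-B\cdot\nabla u=\kappa\varepsilon\Delta B,\\
\nabla\cdot u=\nabla\cdot B=0
\end{cases}\quad\text{in }\Omega. \tag{1.1}
$$
The plate is perfectly conducting, and its surface moves with speed $1-\delta$:
$$u=(1-\delta,0),\qquad B_2=0,\qquad \operatorname{curl}B=0\quad\text{on both faces of }\Sigma. \tag{1.2}$$
Away from the plate the flow is uniform:
$$(u,B)\to(1,0,\sigma,0)\quad\text{as }r-x\to\infty. \tag{1.3}$$
Write $u=\nabla^\perp\psi=(\psi_y,-\psi_x)$ and $B=\nabla^\perp A$. A solution is *symmetric* if $\psi$ and $A$ are odd in $y$.

The similarity equations of the boundary layer are those of Greenspan and Carrier [7]:
$$
\begin{gathered}
\nu f'''+ff''-gg''=0,\qquad \kappa g''+fg'-f'g=0,\\
f(0)=g(0)=0,\quad f'(0)=1-\delta,\quad (f',g')(\infty)=(1,\sigma).
\end{gathered}\tag{1.4}
$$
Introduce parabolic coordinates by $x+iy=\frac\varepsilon2(\xi+i\eta)^2$, $\eta>0$. Our approximate solution is
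$$\psi_s=\varepsilon\xi f(\eta),\quad A_s=\varepsilon\xi g(\eta),\quad u_s=\nabla^\perp\psi_s,\quad B_s=\nabla^\perp A_s. \tag{1.5}$$
It contains the uniform stream, the Prandtl layer and the potential flow caused by the displacement of the layer.

### 1.2. Literature reviews

Flow past a semi-infinite plate is the model problem of boundary layer theory. Its formal theory includes the Oseen solution of Lewis and Carrier [16], Kaplun's use of parabolic coordinates [15], and Imai's second approximation [12], which predicts a constant term in the drag. Bichsel and Wittwer [1] point out that no existence proof is known for the Navier–Stokes problem.

Rigorous work on steady Prandtl expansions began with Guo and Nguyen [11], for a short moving plate. Iyer [13] obtained a global-in-$x$ result for small mismatch. Fixed walls were treated by Guo and Iyer [9], Gao and Zhang [5], Gérard-Varet and Maekawa [6], and globally in $x$ by Iyer and Masmoudi [14]. See [10] for a recent axisymmetric result.

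For MHD, local expansions over a moving plate are due to Ding, Lin and Xie [4] and Ding, Ji and Lin [2]. Liu, Yang and Zhang [18] studied forced shear layers. The starting point of the present paper is the global-in-$x$ study of Ding, Ji and Lin [3], which assumes $\nu=\kappa$, $\delta\ll1$ and $\sigma\ll1$.

None of these rigorous results includes the leading edge. They use periodic domains, or they cut the domain at a section where data adapted to the expansion are prescribed.

| Work | Domain | Wall | Field | Leading edge |
|---|---|---|---|---|
| [13] | quadrant | moving | none | no |
| [14] | quadrant | fixed | none | no |
| [3] | quadrant | moving | $\sigma\ll1$ | no |
| this paper | slit plane | moving | $0\le\sigma<1$ | yes |

### 1.3. Main results and comments

**Theorem 1.1.** *Let $\nu,\kappa>0$, $0\le\sigma<1$ and $\frac12<\alpha<\frac34$. There are $\delta_0,C>0$ such that, for $|\delta|\le\delta_0$ and every $\varepsilon>0$, problem (1.1)–(1.3) has a symmetric solution with*
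$$|u-u_s|+|B-B_s|\le C\delta^2\Big(\frac{\varepsilon}{\varepsilon+r}\Big)^{\alpha}\quad\text{in }\mathbb R^2. \tag{1.6}$$
*The solution lies in $C(\mathbb R^2)\cap H^1_{loc}(\mathbb R^2)$ and is smooth up to each face of the plate away from the edge. After scaling to $\varepsilon=1$, the remainder is unique in a ball of the space $X_s$ of Section 3, whose radius is independent of $\delta$.*

**Corollary 1.1.** *Put $Y=|y|/\sqrt{2\varepsilon x}$ for $x>0$ and $Y=\infty$ for $x\le0$. Then, throughout the plane,*
$$|u-(f'(Y),0)|+|B-(g'(Y),0)|\le C|\delta|\Big(\frac{\varepsilon}{\varepsilon+r}\Big)^{1/2}.$$

Fix a smooth function $\chi$ with $\chi=1$ on $(-\infty,1]$ and $\chi=0$ on $[2,\infty)$. With $\tau=\nu\varepsilon\,\partial_yu_1(x,0^+)$, the drag on a length $L$ of the plate is
$$D(L)=\lim_{t\to0}2\int_0^\infty\tau(x)\big[\chi(x/L)-\chi(x/t)\big]dx .$$

**Theorem 1.2.** *Let $\beta=\lim_{\eta\to\infty}(\eta-f(\eta))$. For the solution of Theorem 1.1 and $L\ge\varepsilon$, the limit $D(L)$ exists and*
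$$D(L)=2\nu f''(0)\sqrt\varepsilon\int_0^\infty\frac{\chi(x/L)}{\sqrt{2x}}dx+\frac\pi2(1-\sigma^2)\beta^2\varepsilon+O\Big(\delta^2\varepsilon\,(\varepsilon/L)^{\alpha-\frac14}\Big).$$

The last theorem uses the size $\Lambda$ defined in (6.1). It measures the distance to the uniform stream in the natural scaling of a boundary layer. The solutions of Theorem 1.1 have $\Lambda\le C|\delta|$.

**Theorem 1.3.** *If $\sigma>1$, every symmetric $H^1_{loc}$ solution of (1.1)–(1.2) satisfies $|\delta|\le C\Lambda^2$, with $C=C(\nu,\kappa,\sigma)$. In particular, for small $\delta\ne0$ there is no solution of size $O(|\delta|)$.*

We add some comments.

(1) To our knowledge, Theorem 1.1 is the first justification of a Prandtl layer that starts at a leading edge, even for the Navier–Stokes equations ($\sigma=0$). The layer is produced by the plate and is not supplied through inflow data.

(2) For $\nu=1$, $\sigma=0$ and the Blasius value $\beta\approx1.2168$, the constant in Theorem 1.2 would be $2.326$. This is the number Imai found formally for the fixed plate.

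(3) Theorems 1.1 and 1.3 identify the Alfvén speed as the threshold for the full equations. For the similarity equations on a fixed plate, the corresponding obstruction is due to Reuter and Stewartson [19].

(4) The condition $B=0$ on the wall, used in [3], cannot be kept when $\sigma>0$. The induction equation integrates to $\kappa\varepsilon\Delta A=u\cdot\nabla A+\text{const}$, and the constant vanishes by the far-field condition. Unique continuation then shows that $B=0$ on a piece of wall forces $B\equiv0$. We therefore use the conducting condition, which [3] leaves open.

(5) The proof needs no higher-order expansion. The derivative loss is handled by two known devices: the quotient by the background velocity [5, 9, 11] and the magnetic good unknown of Liu, Xie and Yang [17]. They give an estimate modulo a lower-order term, which we remove by compactness. The threshold $\frac34$ comes from a vanishing moment in the limiting heat system.

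(6) We do not solve the fixed-plate problem $\delta=1$, which remains open. The case $\sigma=1$ is not covered, and uniqueness is only local.

**Notation.** By scaling we take $\varepsilon=1$ from now on. Let $\rho^2=\xi^2+\eta^2=2r$ and $J(F,G)=\nabla^\perp F\cdot\nabla G$. We use the weights
$$R=(1+r^2)^{1/4},\qquad N=(1+R^2-x)^{1/2},\qquad d=\min\{\operatorname{dist}(\cdot,\Sigma),R\}.$$
Thus $R$ is the thickness of the layer and $N^2\approx1+\eta^2$. One has $d=R$ for large $N$, and
$$
\begin{gathered}
N\lesssim R,\quad |y|\lesssim RN,\quad d\lesssim\rho\min(\eta,1),\quad |\nabla R|+|\nabla N|\lesssim R^{-1},\\
|\partial_xd^2|\lesssim1,\quad \partial_xR^2=x/R^2,\quad \partial_xN^2=-(N^2-1)/R^2 .
\end{gathered}\tag{1.7}
$$

Fix $s\in(2\alpha,\frac32)$ and put $S_n=\{2^n\le R<2^{n+1}\}$, $n\ge0$. For a positive sequence $m$, set
$$\|F\|_m=\sup_n m_n\|F\|_{L^2(S_n)}.$$
For a real number $t$, $\|\cdot\|_t$ refers to $m_n=2^{nt}$. We call $m$ *admissible* if $m_0=1$ and $1\le m_{n+1}/m_n\le2^s$. The *slope* of a weight $\varpi(R)$ is $R\varpi'/\varpi$. Implicit constants depend only on $\nu,\kappa,\sigma,s,\alpha,\chi$, and $c>0$ may decrease from line to line.

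## 2. Construction of the approximate solution

For symmetric flows, (1.1)–(1.2) follows from
$$
\begin{gathered}
\nu\Delta^2\psi=J(\psi,\Delta\psi)-J(A,\Delta A),\qquad \kappa\Delta A=J(\psi,A)\quad\text{in }\Omega,\\
\psi_y=1-\delta\quad\text{on }\Sigma .
\end{gathered}\tag{2.1}
$$
Indeed, $\Omega$ is simply connected, so the pressure exists. The second equation gives $\Delta A=0$ on $\Sigma$.

### 2.1. The self-similar profile

Let $\mathsf D=\operatorname{diag}(\nu,\kappa)$.

**Lemma 2.1.** *For $0\le\sigma<1$ and small $|\delta|$, (1.4) has a solution with*
$$|\partial_\eta^l(f'-1,\ g'-\sigma,\ g-\sigma f)|\le C_l|\delta|e^{-c\eta^2},\qquad l\ge0 .$$

*Proof.* Take $(f',g')$ in a small closed ball about $(1,\sigma)$ in $C_b[0,\infty)$, with $f(0)=g(0)=0$. Solve
$$\mathsf Dz'=-\begin{pmatrix}f&-g\\-g&f\end{pmatrix}z,\qquad z(0)=(1,0).$$
Since $f-|g|\ge c\eta$, we have $(z\cdot\mathsf Dz)'\le-c\eta|z|^2$. Hence $z$ has Gaussian decay and, as an element of $L^1$, depends in a Lipschitz way on $(f',g')$.

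At the centre of the ball the system is cooperative, so $z_1>0$. Therefore $\int_0^\infty z_1\ge c$ on a small ball. For small $\delta$, the map
$$(f',g')\mapsto(1,\sigma)-\delta\,\frac{\int_\eta^\infty z}{\int_0^\infty z_1}$$
is a contraction. Its fixed point satisfies the first equation of (1.4) and the derivative of the second. The second equation holds at $\eta=0$, hence everywhere.

Finally, $g-\sigma f=\kappa g''-(f'-1)g+(g'-\sigma)f$. Higher derivatives are bounded using the equations. ∎

### 2.2. The estimates of the error terms

Let $\omega_s=\Delta\psi_s=\xi f''/\rho^2$ and $j_s=\Delta A_s=\xi g''/\rho^2$. Define
$$(U,H)=(1,\sigma)+(1-\chi(x))\,(f'(\eta)-1,\ g'(\eta)-\sigma),$$
and put $\tilde u=u_s-Ue_1$, $\tilde B=B_s-He_1$. Derivatives of $U$ and $H$ are always taken in $\Omega$.

**Lemma 2.2.** *The pair $(\psi_s,A_s)$ satisfies the boundary condition and the second equation of (2.1) exactly. With $\Gamma=(\eta f'-f)^2-(\eta g'-g)^2$,*
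$$\mathcal R:=\nu\Delta\omega_s-J(\psi_s,\omega_s)+J(A_s,j_s)=-\xi\rho^{-6}\,\Gamma'(\eta). \tag{2.2}$$
*Moreover,*
$$|\partial_x^i\partial_y^l(U-1,H-\sigma)|\lesssim|\delta|R^{-2i-l}e^{-cN^2},\qquad i+l\le3, \tag{2.3}$$
$$
\begin{gathered}
|(\tilde u,\tilde B)|+d|\nabla(\tilde u,\tilde B)|\lesssim|\delta|R^{-1},\\
|\tilde B-\sigma\tilde u|+d|\nabla(\tilde B-\sigma\tilde u)|\lesssim|\delta|R^{-1}e^{-cN^2},
\end{gathered}\tag{2.4}
$$
$$
\begin{gathered}
d^2\,|(\partial_x\omega_s,\ \partial_xj_s,\ \partial_y\omega_s-\Delta U,\ \partial_yj_s-\Delta H)|\lesssim|\delta|R^{-1}e^{-cN^2},\\
d^2|\mathcal R|\lesssim\delta^2R^{-3}e^{-cN^2}.
\end{gathered}\tag{2.5}
$$

*Proof.* The operators $\Delta$ and $J$ equal $\rho^{-2}$ times their $(\xi,\eta)$ versions. This gives the first claim.

The function $h=\xi/\rho^2$ is harmonic, with $h_\eta=-2\eta h/\rho^2$ and $\xi h_\xi=h(2\eta^2/\rho^2-1)$. Therefore
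$$\rho^2\mathcal R=h(\nu f'''+ff''-gg'')'-\frac{2\eta h}{\rho^2}\big[2\nu f'''+\eta f'f''+ff''-\eta g'g''-gg''\big],$$
and (1.4) gives (2.2).

Next, $\nabla\xi=(\xi,\eta)/\rho^2$ and $\nabla\eta=(-\eta,\xi)/\rho^2$. We have $|\partial_x^i\eta|\lesssim\eta\rho^{-2i}$, and $|\partial_x^i\partial_y^l\eta|\lesssim\rho^{-2i-l}$ for $l\ge1$, $\rho\ge1$. In the region $x\le2$ we have $R\lesssim N$, so the Gaussian absorbs any power of $R$. This proves (2.3).

For (2.4), use $|f-\eta f'|\lesssim|\delta|\min(\eta^2,1)$ in
$$u_s=f'e_1+(f-\eta f')\nabla^\perp\xi, \tag{2.6}$$
and argue likewise for $B_s$ and $B_s-\sigma u_s$.

Finally, $\partial_x\omega_s$ and $\partial_y\omega_s-f'''/\rho^2$ are $O(|\delta|\rho^{-3}e^{-c\eta^2})$, while $\Delta U=f'''/\rho^2$ for $x\ge2$. The same holds for $j_s$. Together with $|\Gamma'|\lesssim\delta^2\eta^3e^{-c\eta^2}$ and (1.7), this gives (2.5). ∎

### 2.3. The system for the remainder

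Write $\Phi=(\varphi,a)=(\psi-\psi_s,A-A_s)$ and $Q=(\omega,j)=\Delta\Phi$. Set
$$\vartheta=a-\sigma\varphi,\qquad\Theta=Ua-H\varphi,\qquad\Pi=U\omega-Hj-\varphi\Delta U+a\Delta H .$$
Then (2.1) is equivalent to
$$
\begin{gathered}
\nu\Delta\omega-\partial_x\Pi=\operatorname{div}F+F_0,\qquad\kappa j-\partial_x\Theta=e\quad\text{in }\Omega,\\
\nabla\varphi=0\quad\text{on }\Sigma,
\end{gathered}\tag{2.7}
$$
with
$$
\begin{aligned}
F={}&\tilde u\,\omega-\tilde Bj+\omega\nabla^\perp\varphi-j\nabla^\perp a,\\
F_0={}&\varphi_y\partial_x\omega_s-\varphi_x(\partial_y\omega_s-\Delta U)+\varphi\Delta U_x\\
&-a_y\partial_xj_s+a_x(\partial_yj_s-\Delta H)-a\Delta H_x-\mathcal R,\\
e={}&\tilde u\cdot\nabla\vartheta-(\tilde B-\sigma\tilde u)\cdot\nabla\varphi-U_xa+H_x\varphi+J(\varphi,\vartheta).
\end{aligned}\tag{2.8}
$$

## 3. The linear stability estimates

We now study (2.7) with given data $\mathbf F=(F,F_0,e)$, where $F_1,F_0,e$ are odd in $y$ and $F_2$ is even. The coefficients $U,H$ are any functions that are even in $y$, smooth up to each face, and satisfy (2.3) with fixed constants.

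### 3.1. Function spaces

For odd $Q$, let $\mathcal GQ$ be the odd solution of $\Delta\Phi=Q$ given by the Green function of the half-plane. The space $X_m$ consists of the pairs $\Phi=\mathcal GQ$ with $\nabla\varphi=0$ on $\Sigma$ and finite norm
$$\|\Phi\|_{X_m}=\|N^4Q\|_m+\|N^4d\nabla Q\|_m+\|N^4R^{-2}\vartheta\|_m .$$
The data are measured by
$$\|\mathbf F\|_{Y_m}=\|N^4dF\|_m+\|N^4d^2F_0\|_m+\|N^4e\|_m+\|N^4d\nabla e\|_m .$$

**Proposition 3.1.** *For small $|\delta|$ and $\mathbf F\in Y_s$, problem (2.7) has a unique solution in $X_s$, and $\|\Phi\|_{X_s}\lesssim\|\mathbf F\|_{Y_s}$.*

Introduce the pointwise quantities
$$\ell=\frac{|\nabla\Phi|}R+\frac{|\Phi|}{NR^2},\qquad\mathcal E=\ell+|D^2\Phi|+\frac{|\nabla\varphi|}d+\frac{|\varphi|}{Nd^2}.$$
For admissible $m$, Lemmas A.1 and A.2 give
$$\|\ell\|_m\lesssim\|yQ/R\|_m,\qquad\|\mathcal E\|_m\lesssim\|NQ\|_m. \tag{3.1}$$

Let $\varpi_n(R)$ be comparable to $m_l2^{-|l-n|/4}$ on $S_l$. We obtain it by interpolating and mollifying in $\log R$. Its slope lies in $[-\frac14,\frac74]$, and $|D^i\varpi_n|\lesssim\varpi_nR^{-2i}$ for $i\le2$. Furthermore,
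$$\|F\|_m\approx\sup_n\|\varpi_nF\|_{L^2}. \tag{3.2}$$
All constants below are independent of the admissible sequence $m$.

### 3.2. Localization in the parabolic region

**Lemma 3.1.** *Let $\mathsf M$ be a symmetric matrix field with $c\le\mathsf M\le C$ and $|\mathsf M_x|\lesssim R^{-2}e^{-cN^2}$. Let $\varpi$ have slope in $[-4,2]$. If $V\in H^1_{loc}(\Omega)$, $\varpi N^4V\in L^2$ and*
$$\partial_x(\mathsf MV)-\mathsf D\Delta V=\operatorname{div}G+G_0\quad\text{in }\Omega,$$
*then, in $L^2$ norms,*
$$\|\varpi N^4V\|+\|\varpi N^4d\nabla V\|\lesssim\|\varpi V\|+\|\varpi N^4dG\|+\|\varpi N^4d^2G_0\|.$$

*Proof.* Test with $WV$, where $W=(\varpi N^4d)^2$. The left side is at least
$$c\int W|\nabla V|^2-\frac12\int W_x\,\mathsf MV\cdot V-C\int\Big(W|\mathsf M_x|+\frac{|\nabla W|^2}W\Big)|V|^2 .$$
For $N\ge N_0$ with $N_0$ large, $d=R$ and (1.7) gives
$$-W_x\ge(1-4N^{-2})\frac W{R^2},\qquad\frac{|\nabla W|^2}W\lesssim\frac W{R^2N^2}.$$
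Increasing $N_0$, the last two integrands together exceed $c\,\varpi^2N^8|V|^2$ in this region. For $N\le N_0$ they are $O(\varpi^2|V|^2)$.

Since $|\nabla W|\lesssim W/d$, the right side is handled by the Cauchy–Schwarz inequality. To justify the computation, multiply $W$ by squares of cut-offs near $\Sigma$ and near infinity. The additional terms are bounded by the integral of $\varpi^2N^8|V|^2$ over the transition regions, which tends to zero. ∎

**Lemma 3.2.** *For small $|\delta|$, a solution $\Phi\in X_m$ satisfies $\|\Phi\|_{X_m}\lesssim\|Q\|_m+\|\mathbf F\|_{Y_m}$.*

*Proof.* Let $\mathsf M=\begin{pmatrix}U&-H\\-H&U\end{pmatrix}$. It is uniformly positive because $\sigma<1$. We have $(\Pi,\Delta\Theta)=\mathsf M(Q+\mathbf r)$, where
$$\mathsf M\mathbf r=\big(a\Delta H-\varphi\Delta U,\ \ 2\nabla U\cdot\nabla a-2\nabla H\cdot\nabla\varphi+a\Delta U-\varphi\Delta H\big).$$
By (2.3), $N^4(|\mathbf r|+R|\nabla\mathbf r|)\lesssim|\delta|\mathcal E$. Apply $\Delta$ to the second equation of (2.7). Then $V=Q+\mathbf r$ solves
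$$\partial_x(\mathsf MV)-\mathsf D\Delta V=-\big(\operatorname{div}F+F_0,\ \operatorname{div}\nabla e\big)-\mathsf D\operatorname{div}\nabla\mathbf r. \tag{3.3}$$
Lemma 3.1, (3.1) and (3.2) bound the first two terms of $\|\Phi\|_{X_m}$ by
$$C\big(\|Q\|_m+|\delta|\|NQ\|_m+\|\mathbf F\|_{Y_m}\big).$$
The middle term is absorbed.

Since $\Theta_x=\kappa j-e$, Lemma A.3 and (3.1) give the same bound for $\|N^4R^{-2}\Theta\|_m$. Finally, $N^4R^{-2}|\Theta-\vartheta|\lesssim\ell$. ∎

### 3.3. The energy estimate

**Lemma 3.3.** *Let $w\ge0$ be smooth and compactly supported, with $|D^iw|\le w_*R^{-2i}$ for $i\le2$. Put $\mathcal F=d|F|+Nd^2|F_0|+|e|$. Then*
$$\int w(\nu\omega^2+\kappa j^2)\lesssim\int w_*\big(|\delta|\mathcal E+\ell+\mathcal F\big)\mathcal E. \tag{3.4}$$
*If $(U,H)=(1,\sigma)$ and $\mathbf F=0$, the right side can be replaced by $\int_{\operatorname{supp}\nabla w}w_*\ell\mathcal E$.*

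*Proof.* Write $\mathrm{Err}$ for any term bounded by the right side of (3.4). Put
$$q=\varphi/U,\qquad\theta=\Theta/U=a-Hq,\qquad Z=wq .$$
Then $Z\in H^2_0(\Omega)$ by Lemma A.2, and $\theta\in H^2_{loc}(\mathbb R^2)$. From (2.3) and (2.7),
$$
\begin{gathered}
\Delta Z=w\omega+O\big(w_*(|\delta|\mathcal E+\ell)\big),\\
\theta_x=\kappa j+O(|\delta|\mathcal E+|e|),\qquad\Delta\theta=j-\sigma\omega+O(|\delta|\mathcal E).
\end{gathered}\tag{3.5}
$$
We also have $|\nabla Z|/d+|Z|/(Nd^2)\lesssim w_*\mathcal E$. Testing the first equation of (2.7) with $Z$ therefore gives
$$\nu\int w\omega^2+\int\Pi Z_x=\mathrm{Err}.$$

With $b=U^2-H^2$, we have the identity
$$\Pi=\operatorname{div}(b\nabla q)-(H\Delta\theta-\theta\Delta H).$$
The following integrations by parts hold for smooth $q$ vanishing near $\Sigma$, and extend by density. First,
$$\int\operatorname{div}(b\nabla q)Z_x=\int\Big[\big(\tfrac12(bw)_x-bw_x\big)|\nabla q|^2-bq_x\nabla q\cdot\nabla w-bq\nabla q\cdot\nabla w_x\Big].$$
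This is $O(\int w_*\ell^2)$. Second,
$$-\int(H\Delta\theta-\theta\Delta H)Z_x=\int\theta_x(H\Delta Z+2\nabla H\cdot\nabla Z)+\int\theta(H_x\Delta Z+2\nabla H_x\cdot\nabla Z).$$
By (3.5), this equals $\kappa\sigma\int wj\omega+\mathrm{Err}$. Hence
$$\int w(\nu\omega^2+\kappa\sigma j\omega)=\mathrm{Err}. \tag{3.6}$$

On the other hand,
$$\int w\theta_x\Delta\theta=\int\big(\tfrac12w_x|\nabla\theta|^2-\theta_x\nabla w\cdot\nabla\theta\big)=\mathrm{Err}.$$
By (3.5) this says $\kappa\int wj(j-\sigma\omega)=\mathrm{Err}$. Adding (3.6) proves (3.4). For constant coefficients and zero data, every error term contains a derivative of $w$. ∎

Take $w=\varpi_n^2\chi(R/L)$ and let $L\to\infty$. Together with (3.1), (3.2) and Lemma 3.2, this yields, for small $|\delta|$,
$$\|\Phi\|_{X_m}\lesssim\|yQ/R\|_m+\|\mathbf F\|_{Y_m}. \tag{3.7}$$

**Lemma 3.4.** *If $(U,H)=(1,\sigma)$, $\mathbf F=0$ and $\Phi\in X_0$, then $\Phi=0$.*

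*Proof.* Lemma 3.3 with $w=\chi(R/2^n)$ gives
$$\int_{R\le2^n}|Q|^2\lesssim\|\ell\|_{L^2(S_n)}\|\mathcal E\|_{L^2(S_n)}. \tag{3.8}$$
The right side is bounded, so $Q\in L^2$. Apply Lemma 3.1 with $\varpi=(1+R/L)^{-4}$, which is allowed since $N\lesssim R$. Letting $L\to\infty$ gives $N^4Q\in L^2$. By Lemma A.1, $\ell\in L^2$. The right side of (3.8) therefore tends to zero. ∎

### 3.4. Removal of the lower-order term

**Lemma 3.5.** *For small $|\delta|$, every solution $\Phi\in X_m$ satisfies $\|\Phi\|_{X_m}\lesssim\|\mathbf F\|_{Y_m}$.*

*Proof.* Otherwise there are $\delta_i\to0$, coefficients $U_i,H_i$, admissible sequences $m^i$, and solutions with $\|\Phi_i\|_{X_{m^i}}=1$ and $\|\mathbf F_i\|_{Y_{m^i}}\to0$. By (3.7), $\|yQ_i/R\|_{m^i}\ge c$.

The regions $N>K$ and $|y|<R/K$ contribute $O(1/K)$ to this norm. Hence, for some fixed $K$ and some indices $n_i$,
$$m^i_{n_i}\|Q_i\|_{L^2(S_{n_i}\cap\{N\le K,\ y\ge R/K\})}\ge c. \tag{3.9}$$

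Suppose that $n_i$ is bounded along a subsequence. As $Q_i$ is bounded in $H^1_{loc}(\Omega)$, a further subsequence converges to a nonzero solution in $X_0$ of the homogeneous problem with constant coefficients. This contradicts Lemma 3.4. So we may assume $L=2^{n_i}\to\infty$.

**Step 1. Rescaling.** Put $X=x/L^2$, $Y=y/L$ and
$$\hat\Phi_i=m^i_{n_i}L^{-1/2}\Phi_i,\qquad\hat Q_i=m^i_{n_i}L^{3/2}Q_i .$$
On compact subsets of $\{X>0,\ Y\ge0\}$,
$$R/L\to\sqrt X,\qquad N^2\to1+\frac{Y^2}{2X},\qquad d/L\to\min(Y,\sqrt X).$$
By (3.1), a subsequence of $\hat\Phi_i$ converges weakly in $L^2_XH^2_Y$ on these sets. The limit satisfies $\hat\Phi_{YY}=\hat Q$, with $\hat\Phi=0$ and $\hat\varphi_Y=0$ at $Y=0$.

The functions $\hat\Phi_Y$, $(1+Y)^4\hat Q$ and $\hat\vartheta=\hat a-\sigma\hat\varphi$ lie in $L^2((T,2T)\times\mathbb R_+)$ for every $T>0$. Admissibility of $m^i$ gives
$$\int_T^{2T}\!\!\int_0^\infty(1+Y/\sqrt T)^8|\hat Q|^2\,dY\,dX\lesssim T^{-s},\qquad T\le1. \tag{3.10}$$

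**Step 2. Compactness.** Rescale $V_i$ in the same way as $Q_i$. Equation (3.3) becomes
$$\partial_X\big[\mathsf M_i\hat V_i-L^{-2}\mathsf D\partial_X\hat V_i-L^{-1}G_{1,i}\big]=\mathsf D\partial_Y^2\hat V_i+\partial_YG_{2,i}+G_{0,i}.$$
Here $G_{0,i},G_{1,i},G_{2,i}\to0$ in $L^2_{loc}$ of the open quadrant, and $\partial_Y\hat V_i$, $L^{-1}\partial_X\hat V_i$ are bounded there. The bracket is thus $\mathsf M_0\hat Q_i+o(1)$ in $L^2_{loc}$, where $\mathsf M_0=\begin{pmatrix}1&-\sigma\\-\sigma&1\end{pmatrix}$.

Any fixed mollification of the bracket in $Y$ is bounded in $H^1_{loc}$. Since $\partial_Y\hat Q_i$ is bounded in $L^2_{loc}$, it follows that $\hat Q_i\to\hat Q$ strongly in $L^2_{loc}$. By (3.9), $\hat Q\ne0$. The limit equations are
$$\mathsf M_0\hat Q_X=\mathsf D\hat Q_{YY},\qquad\kappa\hat\jmath=\hat\vartheta_X .$$

**Step 3. The limit vanishes.** Let $v=\hat\Phi_Y=-\int_Y^\infty\hat Q$. The distribution $\mathsf M_0v_X-\mathsf Dv_{YY}$ is independent of $Y$. It is zero, because $v$ is square integrable in $Y$.

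We have $v_1=0$ at $Y=0$, and $(\mathsf M_0v)_2=\hat\vartheta_Y$. Test $\kappa\partial_Yv_2=\hat\vartheta_X$ with $\zeta_Y$, where $\zeta$ need not vanish at $Y=0$. This gives the weak Neumann formulation
$$\iint\kappa\,\partial_Yv_2\,\zeta_Y=\iint(\mathsf M_0v)_2\,\zeta_X .$$
Hence $v(X_1)=e^{-(X_1-X)\mathcal T}v(X)$ for $0<X<X_1$. Here $\mathcal T\ge0$ is the self-adjoint operator of the form $\int\mathsf Dv_Y\cdot\zeta_Y$ on $H_0^1\times H^1$, for the inner product $\int\mathsf M_0v\cdot\zeta$. Moreover, for almost every $X$,
$$\int_0^\infty(\mathsf M_0v)_2\,dY=\hat\vartheta(X,\infty)-\hat\vartheta(X,0)=0. \tag{3.11}$$

Let $\zeta^0\in C_c^\infty(0,\infty)^2$ and $\zeta=e^{-(X_1-X)\mathcal T}\zeta^0$. Then $\zeta$ is bounded in $H^2$ uniformly in $X$, and $\zeta_1=0$ at $Y=0$. By (3.11),
$$\Big|\int\mathsf M_0v(X_1)\cdot\zeta^0\Big|=\Big|\int\mathsf M_0v(X)\cdot(\zeta-\zeta|_{Y=0})\Big|\lesssim\int Y^2|\hat Q(X,Y)|\,dY .$$
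By (3.10), we can choose $X\in(T,2T)$ so that the last integral is $O(T^{3/4-s/2})$. This tends to zero with $T$, since $s<\frac32$. Thus $v=0$, a contradiction. ∎

### 3.5. Proof of Proposition 3.1

Uniqueness and the estimate follow from Lemma 3.5. It remains to prove existence.

**Step 1. Constant coefficients and compactly supported data.** For odd $(Z,W)\in C_c^\infty(\Omega)\times C_c^\infty(\mathbb R^2)$, consider
$$\int\big[\nu\omega\Delta Z+\kappa j\Delta W+(\omega-\sigma j)Z_x+(j-\sigma\omega)W_x\big]=\int\big[F_0Z-F\cdot\nabla Z+e\Delta W\big].$$
When $Q=\Delta(Z,W)$, the left side equals $\int\nu|\Delta Z|^2+\kappa|\Delta W|^2$. By Lemma A.2, the right side is bounded by $C\|\Delta(Z,W)\|_{L^2}$. Lions' version of the Lax–Milgram lemma gives a solution $Q$ in the $L^2$ closure of the functions $\Delta(Z,W)$.

Interior regularity gives $Q\in H^1_{loc}(\Omega)$. As in Lemma 3.4, $N^4Q$ and $N^4d\nabla Q$ lie in $L^2$. Put $\Phi=\mathcal GQ$, so that $\nabla\Phi/R$ and $\Phi/(yR)$ lie in $L^2$ by Lemma A.1. Three facts remain to be checked.

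* *The boundary condition.* By construction and Lemma A.2, $\omega=\Delta\tilde\varphi$ for an odd $\tilde\varphi$ with $D^2\tilde\varphi\in L^2$, $\nabla\tilde\varphi/\operatorname{dist}(\cdot,\Sigma)\in L^2$ and $\nabla\tilde\varphi=0$ on $\Sigma$. Then $\tilde\varphi-\varphi=c_1y$. Since $1/R\notin L^2(\{x>0,|y|<R\})$, we get $c_1=0$.

* *The induction equation.* The function $h=\kappa j-\vartheta_x-e$ is harmonic in $\mathbb R^2$, and $h/R\in L^2$. Hence $h=0$.

* *The decay of $\vartheta$.* For almost every $y$, both $N^4\vartheta_x$ and $\vartheta/R$ lie in $L^2(dx)$. So $\vartheta$ has a limit as $x\to-\infty$, and the limit is zero because $1/R\notin L^2(dx)$. Thus $\vartheta=o(|x|^{-3/2})$, and Lemma A.3 with $\varpi=1$ gives $N^4R^{-2}\vartheta\in L^2$.

Therefore $\Phi\in X_0$ solves (2.7). Apply Lemma 3.5 with $m_n=\min(2^{ns},2^{ls})$ and let $l\to\infty$. This gives $\|\Phi\|_{X_s}\lesssim\|\mathbf F\|_{Y_s}$. General data are treated by multiplying them by $\chi(R/L)$ and taking a weak limit.

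**Step 2. Variable coefficients.** Consider
$$(1,\sigma)+t\chi(x/L)(U-1,H-\sigma),\qquad0\le t\le1,\quad L\ge1.$$
These coefficients satisfy (2.3) with uniform constants, since $R^2\le x+N^2$.

For fixed $L$, changing $t$ to $t'$ changes (2.7) by terms $(F,0,e)$ whose $Y_s$ norm is at most $C_L|t-t'|\|\Phi\|_{X_s}$. The method of continuity and Lemma 3.5 give solvability for $t=1$, with a bound independent of $L$. Letting $L\to\infty$ weakly finishes the proof. ∎

## 4. Nonlinear stability: proof of Theorem 1.1

Let $\Phi\in X_s$. The weights $R$ and $N$ vary by bounded factors on discs of radius $R$, and $\Delta\vartheta=j-\sigma\omega$ in $\mathbb R^2$. Interior estimates give
$$\|N^4R^{-1}\nabla\vartheta\|_s+\|N^4D^2\vartheta\|_s\lesssim\|\Phi\|_{X_s}. \tag{4.1}$$
On the disc $O\subset\Omega$ of radius $d(z)/2$ centred at $z$, any function $h$ satisfies
$$|\nabla h(z)|\lesssim d^{-1}\|\nabla h\|_{L^2(O)}+\|\Delta h\|_{L^2(O)}+d\|\nabla\Delta h\|_{L^2(O)}. \tag{4.2}$$
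Using (3.1) and (4.1), we obtain
$$R|\nabla\varphi|+d|\nabla a|+N^4d|\nabla\vartheta|\lesssim R^{1-s}\|\Phi\|_{X_s}\le\|\Phi\|_{X_s}. \tag{4.3}$$

We now estimate the data (2.8) in $Y_s$.

* By (2.5), $\|N^4d^2\mathcal R\|_{L^2(S_n)}\lesssim\delta^22^{-3n/2}$. The residual therefore contributes $O(\delta^2)$.
* By (2.3)–(2.5), (3.1) and (4.1), the linear terms contribute $O(|\delta|\|\Phi\|_{X_s})$.
* The quadratic terms are bounded by the norms of
$$N^4d|\omega||\nabla\varphi|,\quad N^4d|j||\nabla a|,\quad N^4|\nabla\varphi||\nabla\vartheta|,\quad N^4d|\nabla\varphi||D^2\vartheta|,\quad N^4d|\nabla\vartheta||D^2\varphi| .$$
By (4.3), they are given by a bounded bilinear map $X_s\times X_s\to Y_s$.

By Proposition 3.1, the fixed point map for (2.7)–(2.8) satisfies
$$\|\Phi_{\rm new}\|_{X_s}\lesssim\delta^2+|\delta|\|\Phi\|_{X_s}+\|\Phi\|_{X_s}^2 ,$$
with the corresponding Lipschitz bound. For small $|\delta|$ it is a contraction on a ball of fixed radius. Its fixed point satisfies
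$$\|\Phi\|_{X_s}\lesssim\delta^2. \tag{4.4}$$

By (4.3), $|u-u_s|\lesssim\delta^2R^{-s}$. By (4.2), $\nabla\varphi$ tends to zero at $\Sigma$, including the edge, so $u$ is continuous.

For the magnetic field, $\kappa\Delta a=u\cdot\nabla a-B_s\cdot\nabla\varphi$ holds in $\mathbb R^2$ with bounded coefficients. Let $O_t$ be the disc of radius $t$ centred at $z$. Local $W^{2,p}$ estimates show that $\nabla a$ is continuous and
$$|\nabla a(z)|\lesssim\|\nabla a\|_{L^2(O_1)}+\sup_{O_1}|\nabla\varphi| .$$
Poincaré's inequality on dyadic discs gives
$$\|\nabla a\|_{L^2(O_1)}\lesssim R^{-1}\|\nabla a\|_{L^2(O_R)}+\log(1+R)\|D^2a\|_{L^2(O_R)}\lesssim\delta^2R^{-s}\log(1+R).$$
Since $s>2\alpha$, this proves (1.6). Condition (1.3) follows from (1.6) and (2.6). Smoothness away from the edge is standard regularity for the Stokes and Laplace equations. ∎

*Proof of Corollary 1.1.* For $x>0$ we have $Y^2=\eta^2(1+\eta^2/2x)$ and $r=x+\eta^2$. Hence
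$$|f'(\eta)-f'(Y)|\lesssim|\delta|e^{-c\eta^2}\min(1,\eta^3/x)\lesssim|\delta|(1+r)^{-1}.$$
For $x\le0$, the final bound follows from $\eta^2\ge r$. The same estimates hold for $g'$. Now use (2.6), its analogue for $B_s$, and (1.6). ∎

## 5. The drag: proof of Theorem 1.2

For $Z$ vanishing on $\{y=0\}$, define
$$I(\psi,A;Z)=\int_{y>0}\big[\nu\Delta\psi\,\Delta Z+\Delta\psi\,J(\psi,Z)-\Delta A\,J(A,Z)\big].$$
Let $\chi_L=\chi(r/L)$. Test the vorticity equation in $y>0$ with $y(\chi_L-\chi_t)$. Since $I(\psi,A;y\chi_t)\to0$ as $t\to0$, the limit $D(L)$ exists, and
$$\tfrac12D(L)=-I(\psi,A;y\chi_L).$$
The wall stress of the approximate solution is $\nu f''(0)/\sqrt{2x}$. The same computation gives
$$\nu f''(0)\int_0^\infty\frac{\chi(x/L)}{\sqrt{2x}}dx=-I(\psi_s,A_s;y\chi_L)+\int_{y>0}\mathcal R\,y\chi_L .$$

By (2.2),
$$-\int_{y>0}\mathcal R\,y=\int_0^\infty\eta\,\Gamma'(\eta)\int_0^\infty\frac{\xi^2\,d\xi}{(\xi^2+\eta^2)^2}\,d\eta=\frac\pi4\Gamma(\infty)=\frac\pi4(1-\sigma^2)\beta^2 .$$
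Inserting $\chi_L$ changes this integral by $O(\delta^2L^{-1/2})$.

It remains to compare the two values of $I$. Integration by parts gives
$$\int\Delta\psi\,J(\psi,y\chi_L)=\int\Big[\tfrac12(\psi_x^2-\psi_y^2)\partial_x\chi_L+\psi_x\psi_y\partial_y\chi_L+y\Delta\psi\,J(\psi,\chi_L)\Big],$$
and similarly for $A$. All terms are now supported where $R\approx\sqrt L$. There $|\nabla\chi_L|\lesssim R^{-2}$ and $|\Delta(y\chi_L)|\lesssim|y|R^{-4}$.

In the first two terms, the interaction of $\varphi$ with the uniform stream is $-\int J(\varphi,\chi_L)=0$, and likewise for $a$. On the same annulus, (3.1) and (4.4) give
$$\|\nabla\Phi\|_{L^2}\lesssim\delta^2R^{1-s},\qquad\|yQ\|_{L^1}\lesssim\delta^2R^{5/2-s}.$$
Moreover $\nabla(\psi_s-y)$, $\nabla(A_s-\sigma y)$, $y\omega_s$ and $yj_s$ are $O(R^{3/2})$ in $L^2$, and $u,B$ are bounded.

The two values of $I$ therefore differ by $O(\delta^2R^{1/2-s})=O(\delta^2L^{1/4-\alpha})$. The theorem follows, since the drag for general $\varepsilon$ is $\varepsilon D(L/\varepsilon)$. ∎

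## 6. Sub-Alfvénic streams: proof of Theorem 1.3

In this section $\Phi=(\varphi,a)=(\psi-y,A-\sigma y)$, $Q=(\omega,j)=\Delta\Phi$ and $\vartheta=a-\sigma\varphi$. Define
$$\Lambda=\|N^4Q\|_{-\frac12}+\|N^4R^{-2}\vartheta\|_{-\frac12}+\|R^{-1}\nabla\Phi\|_{-\frac12}+\sup\big(|\Phi_y|+R|\Phi_x|\big). \tag{6.1}$$
For the solutions of Theorem 1.1, Lemma 2.1, (1.6) and (4.4) give $\Lambda\lesssim|\delta|$.

Now let $\sigma>1$ and $\Lambda<\infty$. The equations are
$$\partial_x(\omega-\sigma j)-\nu\Delta\omega+\operatorname{div}(\omega\nabla^\perp\varphi-j\nabla^\perp a)=0,\qquad\vartheta_x-\kappa j+\operatorname{div}(\vartheta\nabla^\perp\varphi)=0 .$$
Interior estimates on discs of radius $R$ give $\|D^2\Phi\|_{-1/2}\lesssim\Lambda$.

Put $X=x/L^2$, $Y=y/L$, $\hat\Phi=\Phi/L$ and $\hat Q=LQ$, and take weak limits as $L\to\infty$ in $X,Y>0$. As in Lemma 3.5, $\hat\Phi_{YY}=\hat Q$ and $\hat\Phi(X,0)=0$. Since $\hat\varphi_Y(X,0)=-\delta$ and $\hat\varphi_Y$ is square integrable in $Y$,
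$$\int_0^\infty\hat\omega\,dY=\delta\quad\text{for almost every }X. \tag{6.2}$$
The limit equations are
$$(\hat\omega-\sigma\hat\jmath)_X-\nu\hat\omega_{YY}+\partial_XF_1+\partial_YF_2=0,\qquad\hat\vartheta_X-\kappa\hat\jmath+\partial_XG_1+\partial_YG_2=0 .$$
The first may be tested with functions $Z$ such that $Z=Z_Y=0$ at $Y=0$. The second needs no boundary condition on the test function, since $\hat\vartheta$ vanishes there before the limit.

On $(T,2T)\times\mathbb R_+$, definition (6.1) gives, for $i=0,1$,
$$
\begin{gathered}
\iint Y^i|\hat Q|\lesssim\Lambda T^{1+i/2},\qquad\iint Y^i\big(|F_1|+\sqrt T|F_2|\big)\lesssim\Lambda^2T^{1+i/2},\\
\iint|\hat\vartheta|\lesssim\Lambda T^2,\qquad\iint\big(|G_1|+\sqrt T|G_2|\big)\lesssim\Lambda^2T^2 .
\end{gathered}
$$

Let $z(Y)\in\mathbb R^2$ be bounded together with its derivatives, with $z(0)=0$ and $z_1'(0)=0$. Test the two equations with $e^{-X}z_1$ and $e^{-X}z_2''$. The bounds above allow us to remove cut-offs at $X=0$ and at infinity. Since $\int\hat\vartheta z_2''\,dY=\int(\hat\jmath-\sigma\hat\omega)z_2\,dY$, the sum is
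$$\iint e^{-X}\,\hat Q\cdot(\mathsf M_0z-\mathsf Dz'')\,dY\,dX=O(\Lambda^2). \tag{6.3}$$

Because $\sigma>1$, the problem $\mathsf M_0\mathbf e=\mu\mathsf D\mathbf e$ has eigenvalues $k_+^2$ and $-k_-^2$, with $k_\pm>0$. Its eigenvectors $\mathbf e_\pm$ form a basis, and the first component of $\mathbf e_-$ is nonzero. Take
$$z=\mathsf M_0^{-1}e_1+c_1\mathbf e_+e^{-k_+Y}+(c_2\cos k_-Y+c_3\sin k_-Y)\,\mathbf e_- .$$
Choose $c_1,c_2$ so that $z(0)=0$, and then $c_3$ so that $z_1'(0)=0$. Since $\mathsf M_0z-\mathsf Dz''=e_1$, (6.2) and (6.3) give $|\delta|\lesssim\Lambda^2$. ∎

## Appendix A. The Hardy inequalities

**Lemma A.1.** *For odd $Q$ and $\Phi=\mathcal GQ$,*
$$\|D^2\Phi\|_{L^2(S_n)}\lesssim\sum_l4^{-|n-l|}\|Q\|_{L^2(S_l)},$$
$$\|\nabla\Phi\|_{L^2(S_n)}+\|\Phi/y\|_{L^2(S_n)}\lesssim\sum_l4^{-|n-l|}\|yQ\|_{L^2(S_l)}.$$

*Proof.* It suffices to take $Q$ supported in $S_l$. For $|n-l|\le1$, use
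$$\|D^2\Phi\|_{L^2}=\|Q\|_{L^2},\qquad\|\Phi/y\|_{L^2}\le2\|\nabla\Phi\|_{L^2}\le4\|yQ\|_{L^2}.$$
For $|n-l|\ge2$, the Green function $G(z,z')$ satisfies
$$|D_z^2G|\lesssim|z-z'|^{-2},\qquad|G|/y+|\nabla_zG|\lesssim y'|z-z'|^{-2}.$$
Here $|z-z'|\approx4^{\max(n,l)}$ and $|S_n|\approx16^n$. The Cauchy–Schwarz inequality concludes. ∎

**Lemma A.2.** *If $\varphi\in H^2_{loc}(\mathbb R^2)$ and $\varphi=|\nabla\varphi|=0$ on $\Sigma$, then*
$$\Big\|\frac{\varphi}{\operatorname{dist}(\cdot,\Sigma)^2}\Big\|_{L^2(S_n)}+\Big\|\frac{\nabla\varphi}{\operatorname{dist}(\cdot,\Sigma)}\Big\|_{L^2(S_n)}\lesssim\|D^2\varphi\|_{L^2(S_n)}.$$

*Proof.* On the circle of radius $r$, the distance to $\Sigma$ is comparable to $r\min(\phi,2\pi-\phi)$, where $\phi$ is the polar angle. Apply the one-dimensional Hardy inequalities in $\phi$. ∎

**Lemma A.3.** *Let $\varpi$ have slope in $[-1,3]$, and put $W=\varpi^2N^8R^{-2}$. Suppose that $\liminf_{x\to-\infty}W\Theta^2=0$ for almost every $y$, which holds in particular if $\varpi N^4R^{-2}\Theta\in L^2$. Then*
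$$\|\varpi N^4R^{-2}\Theta\|_{L^2}\lesssim\|\varpi R^{-2}\Theta\|_{L^2(N\le3)}+\|\varpi N^4\Theta_x\|_{L^2}.$$

*Proof.* By (1.7), $-W_x\ge W/R^2$ for $N\ge3$, and $|W_x|\lesssim W/R^2$ everywhere. On each horizontal line,
$$\int_{x_0}^{x_1}(-W_x)\Theta^2\,dx\le W\Theta^2|_{x=x_0}+2\int_{x_0}^{x_1}W\Theta\Theta_x\,dx .$$
Apply Young's inequality, let $x_0\to-\infty$ along a suitable sequence and $x_1\to\infty$, and integrate in $y$. ∎

## References

1. D. Bichsel, P. Wittwer, Stationary flow past a semi-infinite flat plate: analytical and numerical evidence for a symmetry-breaking solution, *J. Stat. Phys.* 127 (2007).
2. S. Ding, Z. Ji, Z. Lin, Validity of Prandtl layer theory for steady magnetohydrodynamics over a moving plate with nonshear outer ideal MHD flows, arXiv:2009.06247.
3. S. Ding, Z. Ji, Z. Lin, Global-in-$x$ stability of Prandtl layer expansions for steady magnetohydrodynamics flows over a moving plate, arXiv:2203.00380.
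4. S. Ding, Z. Lin, F. Xie, Verification of Prandtl boundary layer ansatz for the steady electrically conducting fluids with a moving physical boundary, arXiv:2001.00324.
5. C. Gao, L. Zhang, On the steady Prandtl boundary layer expansions, *Sci. China Math.* 66 (2023).
6. D. Gérard-Varet, Y. Maekawa, Sobolev stability of Prandtl expansions for the steady Navier–Stokes equations, *Arch. Ration. Mech. Anal.* 233 (2019).
7. H. P. Greenspan, G. F. Carrier, The magnetohydrodynamic flow past a flat plate, *J. Fluid Mech.* 6 (1959).
8. J.-L. Lions, *Équations différentielles opérationnelles et problèmes aux limites*, Springer, 1961.
9. Y. Guo, S. Iyer, Validity of steady Prandtl layer expansions, *Comm. Pure Appl. Math.* 76 (2023).
10. Y. Guo, H. Li, X. Ma, M. Zhang, Validity of three-dimensional axisymmetric steady Prandtl expansion, arXiv:2611.02492.
11. Y. Guo, T. Nguyen, Prandtl boundary layer expansions of steady Navier–Stokes flows over a moving plate, *Ann. PDE* 3 (2017).
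12. I. Imai, Second approximation to the laminar boundary-layer flow over a flat plate, *J. Aeronaut. Sci.* 24 (1957).
13. S. Iyer, Global steady Prandtl expansion over a moving boundary I–III, *Peking Math. J.* 2 (2019) and 3 (2020).
14. S. Iyer, N. Masmoudi, Global-in-$x$ stability of steady Prandtl expansions for 2D Navier–Stokes flows, arXiv:2008.12347.
15. S. Kaplun, The role of coordinate systems in boundary-layer theory, *Z. Angew. Math. Phys.* 5 (1954).
16. J. A. Lewis, G. F. Carrier, Some remarks on the flat plate boundary layer, *Quart. Appl. Math.* 7 (1949).
17. C.-J. Liu, F. Xie, T. Yang, MHD boundary layers theory in Sobolev spaces without monotonicity I: well-posedness theory, *Comm. Pure Appl. Math.* 72 (2019).
18. C.-J. Liu, T. Yang, Z. Zhang, Validity of Prandtl expansions for steady MHD in the Sobolev framework, arXiv:2104.04253.
19. G. E. H. Reuter, K. Stewartson, A nonexistence theorem in magnetofluiddynamics, *Phys. Fluids* 4 (1961).
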